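\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in,bottom=1.25in,left=1.25in,right=1.25in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
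\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Volume minimising Lagrangians in products of projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the product of the equators in a product of $n$ round two-spheres has least volume in its Hamiltonian isotopy class, for every $n$, and that products of great circles are the only minimisers. This was known for $n\leq 2$. More generally, every real form of a product of complex projective spaces is Hamiltonian volume minimising. The proof extends an angle function from the Lagrangian Grassmannian to the Siegel disc. Using moment maps, we show that the theorem fails for Hermitian symmetric spaces of higher rank, even for Hamiltonian stable real forms. We also decide which real forms of complex quadrics minimise, apart from three cases.
\end{abstract}

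A great circle is the shortest curve that divides the round two-sphere into halves of equal area. Around 1990, Oh proposed a generalisation of this fact to K\"ahler manifolds \cite{Oh90,Oh93a}. A closed Lagrangian submanifold $L$ is called Hamiltonian volume minimising if $\vol(\phi(L))\geq \vol(L)$ for every Hamiltonian diffeomorphism $\phi$. The infinitesimal version of this property, Hamiltonian stability, is an eigenvalue condition and has been verified for many examples, see \cite{AO03,BG07,MO09}. Much less is known about the global problem. The first candidates are the real forms of compact Hermitian symmetric spaces, because they are totally geodesic and their Floer homology is understood.

Kleiner and Oh proved that $\RP^n\subset\CP^n$ minimises \cite{Oh90}. Iriyeh, Ono and Sakai proved the same for the product of the equators in $S^2\times S^2$ \cite{IOS03}. The Lagrangian spheres in complex quadrics minimise by \cite{GMZ89,Le93,IST13}, and the real form $\CP^n\subset \CP^n\times\CP^n$ does so by Wirtinger's inequality. To our knowledge, the problem has remained open for the product of three or more equators, and no minimising torus of dimension at least three was known in a K\"ahler--Einstein manifold of positive curvature. The property does not pass to products in general. Round circles in $\C$ minimise, but most products of three or more of them do not \cite{Vit00,IO16}.

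Our main result, Theorem~\ref{thm: main}, states that every real form of a product of complex projective spaces is Hamiltonian volume minimising. The number of factors, their dimensions and their sizes are arbitrary. Corollary~\ref{crl: torus} treats the torus in $(S^2)^n$ and identifies its minimisers. Theorem~\ref{thm: table} shows that the main result does not extend to factors of higher rank. We use two methods, which resemble those with which Aslan studied Lagrangians in the nearly K\"ahler $\CP^3$ \cite{Asl22}.

The first method records the position of a Lagrangian tangent plane, up to the isotropy group, by an angle function. In \cite{Asl22} one angle determines this position. For us the space of positions has large dimension, and we keep only the averaged angle which occurs in Crofton's formula. As in \cite{Oh90,IOS03}, Floer theory then reduces the problem to finding the maximum of this function. The new step, in Section~\ref{sec: angle}, is to extend the function from symmetric unitary matrices to all symmetric contractions. This larger set is closed under Schur complements, so the factors can be removed one at a time. For tori, the argument resembles Mahler's estimates for polynomials in several variables \cite{Mah62}.

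The second method looks for invariant Lagrangians in the zero set of a moment map and studies the volume of the orbits there. Reductions of this kind go back to \cite{HL71}, and \cite{CLU06} contains related Lagrangians built from curves. In Section~\ref{sec: moment}, we use curves which run mostly through orbits of small volume. They give competitors for the real form $\U(k)$ of the Grassmannian $\Gr_k(\C^{2k})$ and for most real forms of quadrics. Oh's conjectures for the Clifford tori in $\CP^n$ and $\C^n$ are not settled here.

\section{Background}

Throughout, $(M,g,J,\omega)$ is a closed K\"ahler manifold of complex dimension $N$. Lagrangians are closed, connected and embedded unless we say otherwise. If $f_\tau\colon L\to M$ is a smooth family of Lagrangian embeddings and the one-forms $f_\tau^*\,\omega(\partial_\tau f_\tau,\cdot)$ are exact, then the submanifolds $f_\tau(L)$ are Hamiltonian isotopic. These forms are always closed, so the condition is automatic if $H^1(L,\R)=0$.

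A minimal Lagrangian is Hamiltonian stable if the second variation of its volume is non-negative for all Hamiltonian deformations. This is necessary for it to be Hamiltonian volume minimising.

\begin{prop}[{\cite{Oh90}}]
\label{prop: stability}
Suppose that $\mathrm{Ric}=\kappa g$. A minimal Lagrangian $L\subset M$ is Hamiltonian stable if and only if the first positive eigenvalue of its Laplacian on functions is at least $\kappa$.
\end{prop}

\subsection{Real Forms}

A real form of $M$ is the non-empty fixed set of an antiholomorphic isometric involution. It is totally geodesic and Lagrangian. Let $Q_n=\{[z]\in\CP^{n+1}\mid \sum z_j^2=0\}$ be the complex quadric. The map $[x+iy]\mapsto x\wedge y$, for $x,y$ orthonormal, identifies $Q_n$ with the space of oriented two-planes in $\R^{n+2}$.

\begin{dfn}
An elementary pair $(M,L)$ is one of the following, with any positive multiple of the standard metric.
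\begin{itemize}
\item[(R)] $M=\CP^n$ and $L=\RP^n$, where $n\geq1$.
\item[(D)] $M=\CP^n\times\CP^n$, with isometric factors, and $L=\{(z,\bar z)\mid z\in\CP^n\}$, where $n\geq 1$.
\item[(S)] $M=Q_n$ and $L\cong S^n$ is the set of planes containing a fixed unit vector, where $n\geq 2$.
\end{itemize}
\end{dfn}

The corresponding groups are $G=\SU(n+1)$, $\SU(n+1)^2$ and $\SO(n+2)$. They act transitively on $M$ by Hamiltonian isometries, and the subgroup preserving $L$ is transitive on $L$. Fix $o\in L$ and let $K\subset G$ be its stabiliser. It acts on $T_oM$ as $\U(n)$, $\U(n)\times\U(n)$ and $\U(1)\cdot\SO(n)$, respectively. For a product of elementary pairs, $G$ and $K$ denote the products of these groups. All Haar measures have total mass one.

\begin{lma}
\label{lma: real forms}
Up to a holomorphic isometry and the order of the factors, every real form of a product of complex projective spaces is a product of pairs of types {\upshape(R)} and {\upshape(D)}.
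\end{lma}
\begin{proof}
The involution permutes the de Rham factors. If it exchanges two of them, its fixed set in their product is the graph of an antiholomorphic isometry, which gives type (D). On a factor which it preserves, it is induced by $z\mapsto S\bar z$, with $S$ unitary and $S\bar S=\pm1$. The existence of a fixed point forces $S\bar S=1$. Then $S$ is symmetric, so $S=UU^T$ with $U$ unitary, and the fixed set is $U\RP^n$.
\end{proof}

\subsection{Counting Intersections}

Let $(M,L)$ be a product of elementary pairs and put $b(L)=\dim H_*(L,\Z_2)$. This number is multiplicative, and it equals $n+1$, $n+1$ and $2$ for the three types.

\begin{lma}
\label{lma: tight}
For almost every $h\in G$, the set $L\cap hL$ has exactly $b(L)$ points.
\end{lma}
\begin{proof}
It suffices to consider one factor. For type (R), the intersection consists of the real eigenlines of the symmetric unitary matrix $hh^T$. For type (D) and $h=(h_1,h_2)$, it corresponds to the eigenlines of $h_1\bar h_2^{-1}$. Generically these matrices have distinct eigenvalues, and in the first case all eigenlines are real. For type (S), exactly two oriented planes contain two given independent vectors.
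\end{proof}

We need the following known cases of the Arnold--Givental inequality.

\begin{prop}
\label{prop: AG}
Assume one of the following conditions.
\begin{itemize}
\item[(i)] No factor has type {\upshape(S)}.
\item[(ii)] $M$ is K\"ahler--Einstein, and $n$ is odd for every factor of type {\upshape(R)}.
\end{itemize}
If $\phi$ is Hamiltonian and $\phi(L)$ is transverse to $L$, then $\#(\phi(L)\cap L)\geq b(L)$.
\end{prop}
\begin{proof}
Case (i) follows from \cite[Theorem A]{Fra04}, which includes the following statement. Let a torus act unitarily on $\C^r$ with proper moment map, and freely on a regular level set. Let an antiunitary involution normalise the torus and preserve this level set. Then the image of its fixed set in the symplectic quotient satisfies the inequality. We apply this to the usual presentation of a product of projective spaces, using $z\mapsto\bar z$ for type (R) and $(z,w)\mapsto(\bar w,\bar z)$ for type (D).

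In case (ii), the factors of $L$ are monotone with a common constant. Their minimal Maslov numbers are $n+1$, $2n+2$ and $2n$, and all of these are even. So the Floer homology of $L$ over $\Z_2$ is defined and invariant under Hamiltonian isotopy \cite{Oh93b}. For each factor it has the same dimension as the ordinary homology. This is proved in \cite{Oh93b} for type (R). For the other types it follows from \cite{Oh96}, because the minimal Maslov number is at least the dimension plus two. Computing with product data shows that the Floer homology of $L$ has dimension $b(L)$.
\end{proof}

For $N$-dimensional real subspaces $\xi,\eta\subset T_oM$, write $|\xi\wedge\eta|$ for the absolute value of the determinant of an orthonormal basis of $\xi$ followed by one of $\eta$. For a Lagrangian plane $\xi$ put
\[
\sigma(\xi)=\int_K|\xi\wedge k\,T_oL|\,\dd k.
\]
This is $K$ invariant, so it defines a $G$ invariant function on the Lagrangian planes at all points of $M$. Since $L$ is homogeneous, the Crofton--Poincar\'e formula takes the following form.

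\begin{prop}[{\cite[Theorem 3.8]{How93}}]
\label{prop: crofton}
There is a constant $c>0$ such that every Lagrangian $P\subset M$ satisfies
\[
\int_G\#(P\cap hL)\,\dd h=c\int_P\sigma(T_xP)\,\dd\!\vol_P(x).
\]
\end{prop}

\section{An Angle Function for Lagrangians}
\label{sec: angle}

The aim of this section is to show that $\sigma$ takes its largest value on the tangent planes of $L$.

\subsection{The Linear Model}

Choose unitary coordinates on $T_oM\cong\C^N$ which respect the factors. Let
\[
\D_N=\{Z\in\C^{N\times N}\mid Z^T=Z,\ \|Z\|\leq1\}
\]
be the closed Siegel disc, where $\|\cdot\|$ is the operator norm. Let $\Lambda_N\subset\D_N$ be the set of symmetric unitary matrices. The Lagrangian plane $\xi=U\R^N$, with $U$ unitary, corresponds to $S_\xi=UU^T\in\Lambda_N$. Thus $\xi=\{z\mid S_\xi\bar z=z\}$, and a unitary matrix $k$ acts by $S\mapsto kSk^T$.

\begin{lma}
\label{lma: angle}
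Lagrangian planes $\xi,\eta$ satisfy $|\xi\wedge\eta|=2^{-N}|\det(1-\bar S_\xi S_\eta)|$.
\end{lma}
\begin{proof}
Write $\xi=U\R^N$, $\eta=V\R^N$ and $W=U^{-1}V$. Then $|\xi\wedge\eta|=|\det\im W|$. Now use $W-\bar W=U^{-1}(S_\eta-S_\xi)\bar V$ and $S_\xi^{-1}=\bar S_\xi$.
\end{proof}

The right-hand side makes sense when $\bar S_\xi$ is replaced by any element of $\D_N$. For a probability measure $m$ on $\Lambda_N$, define
\[
A_m(Z)=\int_{\Lambda_N}|\det(1-ZR)|\,\dd m(R),\qquad a(m)=\max_{Z\in\D_N}A_m(Z).
\]
The measure belonging to $(M,L)$ is the distribution of $kS_{T_oL}k^T$ for $k\in K$. By Lemma~\ref{lma: angle}, it satisfies
\begin{equation}
\label{eq: sigma}
\sigma(\xi)=2^{-N}A_m(\bar S_\xi).
\end{equation}

\begin{dfn}
The pair $(M,L)$ is extremal if $A_m(\bar S_{T_oL})=a(m)$.
\end{dfn}

Note that the maximum is taken over the whole disc. This matters for products, since the diagonal blocks of a unitary matrix are in general only contractions.

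\subsection{Removing a Factor}

Let $N=N_1+N_2$ and write $Z_{11},Z_{12},Z_{21},Z_{22}$ for the blocks of $Z\in\D_N$. Then $Z_{22}\in\D_{N_2}$.

\begin{lma}
\label{lma: schur}
For every probability measure $m_1$ on $\Lambda_{N_1}$, every $R_2\in\Lambda_{N_2}$ and every $Z\in\D_N$,
\[
\int_{\Lambda_{N_1}}\big|\det\big(1-Z(R_1\oplus R_2)\big)\big|\,\dd m_1(R_1)\leq a(m_1)\,|\det(1-Z_{22}R_2)|.
\]
\end{lma}
\begin{proof}
By continuity we may assume $\|Z\|<1$. Then $\bar R_2-Z_{22}$ is invertible, and we put
\[
Z'=Z_{11}+Z_{12}(\bar R_2-Z_{22})^{-1}Z_{21}.
\]
This matrix is symmetric and does not depend on $R_1$. Since $R_2(1-Z_{22}R_2)^{-1}=(\bar R_2-Z_{22})^{-1}$, the Schur complement formula gives
\[
\det\big(1-Z(R_1\oplus R_2)\big)=\det(1-Z_{22}R_2)\,\det(1-Z'R_1).
\]
It remains to check that $\|Z'\|\leq1$. Given $v\in\C^{N_1}$, let $w=(\bar R_2-Z_{22})^{-1}Z_{21}v$. Then $Z(v,w)=(Z'v,\bar R_2w)$. As $R_2$ is unitary, we obtain $|Z'v|^2+|w|^2\leq|v|^2+|w|^2$.
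\end{proof}

Write $m_1\oplus m_2$ for the distribution of $R_1\oplus R_2$ when $R_1$ and $R_2$ are independent with distributions $m_1$ and $m_2$. This is the measure belonging to a product of two pairs.

\begin{prop}
\label{prop: product}
For all $Z\in\D_N$,
\begin{equation}
\label{eq: product}
A_{m_1\oplus m_2}(Z)\leq a(m_1)\,A_{m_2}(Z_{22}).
\end{equation}
Moreover $a(m_1\oplus m_2)=a(m_1)a(m_2)$, and a product of extremal pairs is extremal.
\end{prop}
\begin{proof}
Integrate Lemma~\ref{lma: schur} over $R_2$. The other claims follow from \eqref{eq: product} and the identity $A_{m_1\oplus m_2}(Z_1\oplus Z_2)=A_{m_1}(Z_1)A_{m_2}(Z_2)$.
\end{proof}

\subsection{The Elementary Factors}

In what follows, $\int\dd t$ denotes the average over the unit circle $|t|=1$.

\begin{lma}
\label{lma: RS}
Pairs of types {\upshape(R)} and {\upshape(S)} are extremal.
\end{lma}
\begin{proof}
For type (R), the function $A_m$ is invariant under $Z\mapsto U^TZU$ for all $U\in\U(n)$. In particular it is constant on $\Lambda_n$. By the Takagi factorisation, it suffices to bound it on diagonal matrices. The function $A_m(\diag(r_1,\dots,r_n))$ is continuous on the closed unit polydisc and subharmonic in each variable. So it attains its maximum at a point where all $|r_j|=1$, and the corresponding matrix lies in $\Lambda_n$.

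For type (S), the measure $m$ is uniform on the scalar matrices $t\cdot1$ with $|t|=1$, and $S_{T_oL}$ is one of them. The eigenvalues $\lambda_j$ of $Z\in\D_n$ satisfy $|\lambda_j|\leq1$. H\"older's inequality and subharmonicity give
\[
A_m(Z)=\int\prod_{j=1}^n|1-t\lambda_j|\,\dd t\leq\prod_{j=1}^n\Big(\int|1-t\lambda_j|^n\,\dd t\Big)^{1/n}\leq\int|1-t|^n\,\dd t=A_m(\bar S_{T_oL}).\qedhere
\]
\end{proof}

Type (D) needs an induction, and the inductive step rests on an estimate for $2\times2$ matrices.

\begin{lma}
\label{lma: 2x2}
If $\left(\begin{smallmatrix}\alpha&\beta\\ \beta&\delta\end{smallmatrix}\right)\in\D_2$, then
\[
\int\big|(1-t\beta)^2-t^2\alpha\delta\big|\,\dd t\leq1+|\beta|^2+\tfrac12|\delta|^2.
\]
\end{lma}
\begin{proof}
We may assume $|\beta|<1$. Put $w=1-t\beta$ and $f=w^2-t^2\alpha\delta$. Then
\[
|f|\leq\frac{|w|^2}{2}+\frac{|f|^2}{2|w|^2}=|w|^2-\re\Big(\alpha\delta\,\frac{t^2\bar w}{w}\Big)+\frac{|\alpha\delta|^2}{2|w|^2}.
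\]
On the unit circle $t^2\bar w/w=t(t-\bar\beta)/(1-t\beta)$. This function is holomorphic on the disc and vanishes at zero, so its average is zero. The averages of $|w|^2$ and $|w|^{-2}$ are $1+|\beta|^2$ and $(1-|\beta|^2)^{-1}$. Finally $|\alpha|^2\leq1-|\beta|^2$, because the first column of a contraction has length at most one.
\end{proof}

\begin{lma}
\label{lma: D}
Pairs of type {\upshape(D)} are extremal.
\end{lma}
\begin{proof}
For $k\in\U(n)$ put $R_k=\left(\begin{smallmatrix}0&k\\ k^T&0\end{smallmatrix}\right)$. The plane $T_oL=\{(v,\bar v)\}$ corresponds to $R_1$, and the measure $m_n$ of the pair is the distribution of $R_k$ for Haar distributed $k$. The exterior powers of $\C^n$ are irreducible and pairwise inequivalent, so Schur orthogonality gives
\[
A_{m_n}(\bar R_1)=\int_{\U(n)}|\det(1-k)|^2\,\dd k=n+1.
\]
We show that $a(m_n)\leq(1+\frac1n)\,a(m_{n-1})$, where $a(m_0)=1$. This implies $a(m_n)\leq n+1$.

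We reduce the size of $k$ by one, as is done for characteristic polynomials in \cite{BHNY08}. Let $U_1,U_2\in\U(n)$, $k'\in\U(n-1)$ and $t\in\U(1)$ be independent and Haar distributed. Then $k=U_1(k'\oplus t)U_2^T$ is Haar distributed. With $U=U_1\oplus U_2$ we have
\[
\det(1-ZR_k)=\det(1-U^TZU\,R_{k'\oplus t}),
\]
and $R_{k'\oplus t}=R_{k'}\oplus R_t$ after a permutation of the coordinates. Write
\[
Z=\begin{pmatrix}E&B\\ B^T&D\end{pmatrix}\in\D_{2n}
\]
with blocks of size $n$, and let $u,v$ be the last columns of $U_1,U_2$. The diagonal block of $U^TZU$ which corresponds to $R_t$ has entries
\[
\alpha=u^TEu,\qquad\beta=u^TBv,\qquad\delta=v^TDv.
\]
Integrate over $k'$ using Lemma~\ref{lma: schur}, and then over $t$ using Lemma~\ref{lma: 2x2}. This gives
\[
A_{m_n}(Z)\leq a(m_{n-1})\,\mathbb{E}\big(1+|\beta|^2+\tfrac12|\delta|^2\big),
\]
where $\mathbb{E}$ is the average over the independent, uniformly distributed unit vectors $u,v$. Let $\|\cdot\|_2$ be the Hilbert--Schmidt norm. Since $D$ is symmetric and $\mathbb{E}(v_iv_j\bar v_r\bar v_s)=(\delta_{ir}\delta_{js}+\delta_{is}\delta_{jr})/(n(n+1))$, we have
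\[
\mathbb{E}|\beta|^2=\frac{\|B\|_2^2}{n^2},\qquad\mathbb{E}|\delta|^2=\frac{2\|D\|_2^2}{n(n+1)}.
\]
Each of the last $n$ columns of $Z$ has length at most one, so $\|B\|_2^2+\|D\|_2^2\leq n$. Hence the average is at most $1+\frac1n$.
\end{proof}

\subsection{Minimising Real Forms}

We now combine the linear estimates with the intersection counts.

\begin{thm}
\label{thm: main}
Let $M=\CP^{n_1}\times\dots\times\CP^{n_r}$, where each factor carries any positive multiple of the Fubini--Study metric. Every real form $L\subset M$ satisfies
\[
\vol(\phi(L))\geq\vol(L)
\]
for all Hamiltonian diffeomorphisms $\phi$ of $M$. The same holds for every product of elementary pairs which satisfies condition {\upshape(ii)} of Proposition~\ref{prop: AG}.
\end{thm}
\begin{proof}
By Lemma~\ref{lma: real forms}, in both cases $(M,L)$ is a product of elementary pairs to which Proposition~\ref{prop: AG} applies. It is extremal by Lemmas~\ref{lma: RS} and~\ref{lma: D} and Proposition~\ref{prop: product}. By \eqref{eq: sigma}, the function $\sigma$ is therefore bounded by its value $\sigma_0>0$ on the tangent planes of $L$.

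Let $P=\phi(L)$. By Sard's theorem, $P$ is transverse to $hL$ for almost every $h\in G$. Since $h^{-1}\phi$ is Hamiltonian, we have $\#(P\cap hL)\geq b(L)$ for these $h$. Proposition~\ref{prop: crofton} and Lemma~\ref{lma: tight} now give
\begin{equation}
\label{eq: chain}
\begin{split}
c\,\sigma_0\vol(P)&\geq c\int_P\sigma(T_xP)\,\dd\!\vol_P=\int_G\#(P\cap hL)\,\dd h\\
&\geq b(L)=\int_G\#(L\cap hL)\,\dd h=c\,\sigma_0\vol(L).
\end{split}
\end{equation}
\end{proof}

\begin{crl}
\label{crl: torus}
Let $M$ be a product of $n$ round two-spheres of radii $r_1,\dots,r_n$. If $P\subset M$ is Hamiltonian isotopic to the product of the equators, then
\[
\vol(P)\geq(2\pi)^n\,r_1\cdots r_n.
\]
Equality holds if and only if $P$ is a product of great circles.
\end{crl}
\begin{proof}
The inequality is a special case of Theorem~\ref{thm: main}, and products of great circles give equality. Conversely, suppose that equality holds. Then $\sigma(T_xP)=\sigma_0$ for all $x\in P$ by \eqref{eq: chain}. Let $Z=\bar S_{T_xP}$. For a single sphere, $a(m)=\int|1-t|\,\dd t=4/\pi$. We apply \eqref{eq: product} with the $j$-th sphere as the second factor and obtain
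\[
(4/\pi)^n=A_m(Z)\leq(4/\pi)^{n-1}\int|1-tZ_{jj}|\,\dd t.
\]
The last integral equals $\sum_{l\geq0}\binom{1/2}{l}^2|Z_{jj}|^{2l}$, which is strictly increasing in $|Z_{jj}|$. Hence $|Z_{jj}|=1$ for every $j$. So $Z$ is diagonal, and $T_xP$ is a product of real lines, one in each factor.

Each projection $P\to S^2$ therefore has constant rank one, and $P$ is locally a product of arcs. For $x\in P$, intersect $P$ with the $j$-th coordinate sphere through $x$, and let $\gamma_j(x)\subset S^2$ be the component through $x$. This is a smooth simple closed curve. Along it, the germ of the complementary local factor of $P$ is locally constant, hence constant. By compactness of the curve, $\gamma_j(x)$ is locally constant in $x$. As $P$ is connected, it follows that $P=\gamma_1\times\dots\times\gamma_n$.

A simple closed curve which does not bisect the area of $S^2$ can be displaced from itself by a Hamiltonian isotopy. By Proposition~\ref{prop: AG}, $P$ cannot be displaced, so every $\gamma_j$ bisects the area. By the isoperimetric inequality, $\gamma_j$ has length at least $2\pi r_j$, with equality only for a great circle.
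\end{proof}

\section{Competitors from Moment Maps}
\label{sec: moment}

We now turn to irreducible spaces of higher rank. Here we find real forms which are Hamiltonian stable but can be deformed to Lagrangians of smaller volume.

\subsection{Moment Maps and Orbit Volumes}

Let a compact group $H$ act on $M$ by holomorphic isometries, with fundamental vector fields $K^\xi$. Following \cite{Asl22}, consider the map $\mu\colon M\to\Lambda^2\mathfrak h^*$ given by $\mu(\xi,\eta)=\omega(K^\xi,K^\eta)$. It vanishes exactly on the isotropic orbits, so every invariant Lagrangian lies in $\mu^{-1}(0)$. In our examples, an open part of this set is swept out by orbits of dimension $N-1$ over a surface. We will verify the hypotheses of the next lemma directly.

\begin{lma}
\label{lma: reduction}
Let $\mathcal O$ be a closed manifold of dimension $N-1$, let $X$ be a Riemann surface with a conformal metric, and let $F\colon\mathcal O\times X\to M$ be an immersion. Assume the following.
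\begin{itemize}
\item[(a)] The maps $F(y,\cdot)$ are holomorphic and isometric.
\item[(b)] The maps $F(\cdot,x)$ are isotropic and induce the volume $\nu(x)$ on $\mathcal O$.
\item[(c)] The tangent spaces of the two factors have Hermitian orthogonal images.
\end{itemize}
Then $F^*\omega$ is the pull-back of the area form of $X$. For every curve $\gamma\subset X$, the restriction of $F$ to $\mathcal O\times\gamma$ is a Lagrangian immersion of volume $\int_\gamma\nu\,\dd\ell$.
\end{lma}
\begin{proof}
By (c), neither $F^*g$ nor $F^*\omega$ has mixed terms. The claims follow from (a) and (b).
\end{proof}

Let $s$ be the colatitude and $\varphi$ the longitude on the unit sphere. Call a smooth function $\psi\colon\R\to(-1,1)$ $k$-admissible if it has period $2\pi/k$ and mean zero. It defines the closed curve $\gamma_\psi=\{\cos s=\psi(\varphi)\}$, and we put
\[
\ell_r(\psi)=\int_{\gamma_\psi}\sin^rs\,\dd\ell.
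\]
The equator has $\ell_r(0)=2\pi$.

\begin{lma}
\label{lma: lune}
If $k\geq2$ and $r\geq k^2-1$, there is a $k$-admissible $\psi$ with $\ell_r(\psi)<2\pi$.
\end{lma}
\begin{proof}
Take $\psi_\varepsilon(\varphi)=(1-\varepsilon)\tanh(\varepsilon^{-1}\sin k\varphi)$. The circle splits into $2k$ intervals on which this function is monotone. Since $\dd\ell\leq|\dd s|+|\dd\varphi|$,
\[
\ell_r(\psi_\varepsilon)\leq2k\int_0^\pi\sin^rs\,\dd s+\int_0^{2\pi}(1-\psi_\varepsilon^2)^{r/2}\,\dd\varphi.
\]
The last term tends to zero with $\varepsilon$. Using $\cos x\leq e^{-x^2/2}$ for $|x|\leq\pi/2$, the first term is at most
\[
2k\sqrt{2\pi/r}\leq2\sqrt{8\pi/3}<2\pi.\qedhere
\]
\end{proof}

\subsection{The Grassmannian}

In $\Gr_k(\C^k\oplus\C^k)$ we use the chart of graphs of $k\times k$ matrices $W$. The metric is
\[
\tr\big((1+W^*W)^{-1}\,\dd W^*\,(1+WW^*)^{-1}\,\dd W\big),
\]
with Einstein constant $4k$. The involution $W\mapsto(W^*)^{-1}$ has the real form $\U(k)$ as its fixed set.

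\begin{prop}
\label{prop: Uk}
For $k\geq2$, the real form $\U(k)\subset\Gr_k(\C^{2k})$ is Hamiltonian stable and is not Hamiltonian volume minimising.
\end{prop}
\begin{proof}
The induced metric on $\U(k)$ is $\frac14\tr(Y^*Y)$. The Laplace eigenvalue of the representation with highest weight $\lambda_1\geq\dots\geq\lambda_k$ is
\[
4\Big(\sum_j\lambda_j^2+\sum_{i<j}(\lambda_i-\lambda_j)\Big).
\]
For $\lambda\neq0$ this is at least $4k$, so Proposition~\ref{prop: stability} gives stability.

Let $H=\SU(k)\times\SU(k)$, and define $F\colon\SU(k)\times\C^*\to\Gr_k(\C^{2k})$ by $F(U,z)=zU$. Tangent vectors have the form $(\dot z+zY)U$ with $Y\in\mathfrak{su}(k)$. At these points the Hermitian metric is the flat one divided by $(1+|z|^2)^2$. The matrices $Y$ are traceless and have real inner products with each other, so Lemma~\ref{lma: reduction} applies. Put $z=\tan(s/2)e^{i\varphi}$. Then $X=\C^*$ carries a multiple of the round metric, and $\nu$ is a multiple of $\sin^{k^2-1}s$.

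The map $F$ only identifies the points $(\zeta^{-1}U,\zeta z)$ with $\zeta^k=1$. Hence, for $k$-admissible $\psi$ and $0\leq\tau\leq1$, the image of $\SU(k)\times\gamma_{\tau\psi}$ is an embedded Lagrangian $L_\tau$, and $L_0=\U(k)$. The area form of the sphere is $\pm\,\dd(\cos s)\wedge\dd\varphi$. So the variation one-form of this family is a constant multiple of $\psi(\varphi)\,\dd\varphi$. It is exact on $L_\tau$, because a primitive of $\psi$ has period $2\pi/k$. Thus $L_1$ is Hamiltonian isotopic to $\U(k)$, and
\[
\vol(L_1)/\vol(L_0)=\ell_{k^2-1}(\psi)/2\pi.
\]
By Lemma~\ref{lma: lune}, this ratio can be made smaller than one.
\end{proof}

\subsection{The Quadric}

Normalise the metric on $Q_n$ by using representatives with $|z|^2=2$, so that the Einstein constant is $n$. Up to congruence, the real forms of $Q_n$ are
\[
Q_{p,q}=\{[x+iy]\mid x\in S^p\subset\R^{p+1},\ y\in S^q\subset\R^{q+1}\},\qquad p+q=n,\quad0\leq p\leq q,
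\]
where $\R^{n+2}=\R^{p+1}\oplus\R^{q+1}$, see for example \cite{IST13}. They are isometric to $(S^p\times S^q)/\Z_2$, with unit spheres. For $p\geq1$ the first positive eigenvalue is $\min(p+q,2p+2)$. By Proposition~\ref{prop: stability}, $Q_{p,q}$ is then Hamiltonian stable exactly when $q\leq p+2$.

Assume $p\geq1$. Split $\R^{n+2}=\R^{q+1}\oplus\R^p\oplus\R$ and let $H=\SO(q+1)\times\SO(p)$. We identify the conic $Q_1$ isometrically with the unit sphere, by sending an oriented plane to its unit normal $e=(e_0,e_1,e_2)$. A representative $(z_0,z_1,z_2)$ of $e$ satisfies $|z_j|^2=1-e_j^2$. Define
\[
F(y,x,e)=[z_0y,\,z_1x,\,z_2],\qquad y\in S^q,\quad x\in S^{p-1}.
\]
The vectors $(z_0\dot y,z_1\dot x,0)$ have real inner products with each other. They are Hermitian orthogonal to $(z_0y,z_1x,z_2)$ and to $(\dot z_0y,\dot z_1x,\dot z_2)$. So Lemma~\ref{lma: reduction} applies wherever the function
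\begin{equation}
\label{eq: nu}
\nu(e)=\vol(S^q\times S^{p-1})\,(1-e_0^2)^{q/2}(1-e_1^2)^{(p-1)/2}
\end{equation}
is positive. The equator $e_0=0$ sweeps out $Q_{p,q}$.

\begin{prop}
\label{prop: quadric}
The real form $Q_{p,q}$ is not Hamiltonian volume minimising in each of the following cases: $p=1$ and $q\geq3$; $2\leq p<q$; $p=q\geq4$.
\end{prop}
\begin{proof}
Let $p=1$ and fix $x=1$. Away from the poles $e_0=\pm1$, the map $F$ only identifies $(y,e)$ with $(-y,e')$, where $e'$ is obtained from $e$ by rotating through $\pi$ about the polar axis. Moreover $\nu$ is a multiple of $\sin^qs$. So the argument of Proposition~\ref{prop: Uk} applies, with $2$-admissible functions and $r=q\geq3$.

Now let $p\geq2$. If two points with $\nu>0$ have the same image under $F$, then their components $x$ and $y$ agree up to sign. The corresponding sign changes of $z_0$ and $z_1$ act on $e$ by the rotations through $\pi$ about the coordinate axes. The region $\Omega=\{e_1>0,\ e_2>0\}$ is disjoint from its images under these rotations. So $F$ is an injective immersion over $\Omega$, and its image misses the orbits over $(0,1,0)$ and $(0,0,1)$.

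For a smooth function $\chi\colon(0,\frac\pi2)\to[0,\frac\pi2)$ with compact support, consider the arc
\[
e(\varphi)=\big(\sin\chi(\varphi),\ \cos\chi(\varphi)\cos\varphi,\ \cos\chi(\varphi)\sin\varphi\big)\in\Omega.
\]
Let $L_\chi$ be the union of the orbits over this arc and over its two end points. Then $L_0=Q_{p,q}$, and $L_\chi$ agrees with $L_0$ near the two end orbits. Hence the $L_{\tau\chi}$, for $0\leq\tau\leq1$, form a smooth family of embedded Lagrangians. They are Hamiltonian isotopic, because $H^1(Q_{p,q},\R)=0$.

Choose $\chi_\varepsilon$ to increase from $0$ to $\frac\pi2-\varepsilon$ on $[\varepsilon,2\varepsilon]$, to stay constant until $\frac\pi2-2\varepsilon$, and to decrease to $0$ on $[\frac\pi2-2\varepsilon,\frac\pi2-\varepsilon]$. Put
\[
I_j=\int_0^{\pi/2}\sin^j\theta\,\dd\theta,\qquad T=\int_0^{\pi/2}\cos^q\theta\,\sin^{p-1}\theta\,\dd\theta.
\]
We insert $\dd\ell\leq|\dd\chi|+\cos\chi\,|\dd\varphi|$ and \eqref{eq: nu} into Lemma~\ref{lma: reduction}. As $\varepsilon\to0$, the $\dd\varphi$ term tends to zero. Up to the constant in \eqref{eq: nu}, the increasing part contributes $T$ and the decreasing part $I_q$, while $L_0$ has volume $I_{p-1}$. Therefore
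\[
\limsup_{\varepsilon\to0}\frac{\vol(L_{\chi_\varepsilon})}{\vol(L_0)}\leq\frac{T+I_q}{I_{p-1}}.
\]

It remains to show that this bound is less than one. With $j=q-p+1$, the symmetry $\theta\mapsto\frac\pi2-\theta$ gives
\[
T=2^{1-p}\int_0^{\pi/2}\sin^{p-1}(2\theta)\,\frac{\cos^j\theta+\sin^j\theta}{2}\,\dd\theta.
\]
Recall that $I_{p+1}=\frac{p}{p+1}I_{p-1}$. If $q>p$, then $T\leq2^{-p}I_{p-1}$ and $I_q\leq I_{p+1}$. The bound is then at most $2^{-p}+\frac p{p+1}$, which is less than one for $p\geq2$. If $q=p$, then $T\leq2^{1/2-p}I_{p-1}$, and the Cauchy--Schwarz inequality gives
\[
I_p\leq\sqrt{I_{p-1}I_{p+1}}\leq\Big(1-\frac1{2p+2}\Big)I_{p-1}.
\]
Since $2^{p-1/2}>2p+2$ for $p\geq4$, the bound is again less than one.
\end{proof}

The sphere $Q_{0,n}$ is elementary of type (S), and $Q_{1,1}$ is the product of the equators in $Q_2=S^2\times S^2$. Together with Theorem~\ref{thm: main}, Propositions~\ref{prop: Uk} and~\ref{prop: quadric} give the following summary.

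\begin{thm}
\label{thm: table}
The real forms below have the stated properties. In the rows for quadrics, $1\leq p\leq q$ and $(p,q)$ is none of $(1,1)$, $(1,2)$, $(2,2)$, $(3,3)$.
\begin{center}
\upshape
\begin{tabular}{l l c c}
Real form & Ambient space & Hamiltonian stable & Minimising\\
\hline
any & product of projective spaces & yes & yes\\
$Q_{0,n}$ and $Q_{1,1}$ & $Q_n$ and $Q_2$ & yes & yes\\
$Q_{p,q}$, $q\leq p+2$ & $Q_{p+q}$ & yes & no\\
$Q_{p,q}$, $q\geq p+3$ & $Q_{p+q}$ & no & no\\
$\U(k)$, $k\geq2$ & $\Gr_k(\C^{2k})$ & yes & no
\end{tabular}
\end{center}
\end{thm}

\begin{rmk}
The second row was known, as recalled in the introduction, and the fourth follows from Proposition~\ref{prop: stability}. We do not know whether $Q_{1,2}$, $Q_{2,2}$ and $Q_{3,3}$ minimise. They are the only real forms of quadrics left undecided.
\end{rmk}

\end{document}
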